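\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\newcommand{\W}{\mathsf{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Id}{\mathbf{1}}
\allowdisplaybreaks

\begin{document}
\title{Spatially Coupled Polar Codes Universally Achieve the Holevo Capacity under Quasi-Polynomial Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider memoryless channels whose outputs are quantum states. Polar codes are known to reach the Holevo capacity of such channels. Outside of special families, such as commuting or pure outputs, the known decoders which operate within $\epsilon$ of capacity have a size that is exponential in a power of $1/\epsilon$.

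We show that size $\exp(O(\log^2(1/\epsilon)/\log\log(1/\epsilon)))$ suffices for every channel. More precisely, for each rate we exhibit one explicit binary linear code, of length polynomial in $1/\epsilon$, which a quantum circuit of this size decodes on every symmetric binary-input channel of given output dimension whose capacity exceeds the rate by $\epsilon$. The circuit depends on the channel, but the code does not. The same size suffices to reach the Holevo information of an arbitrary channel, and the hashing rate for one-way entanglement distillation from an arbitrary state.

The key step is a sum-product recursion for mixed states. Its messages are circuits for two operators, one of which is the logarithm of the state. We do not obtain decoders of polynomial size, and we close with this and other open problems.
\end{abstract}

\section{Introduction}

\subsection{Historical Perspective}
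Shannon's theorem says that one can communicate at any rate below capacity. Much of coding theory asks what this costs as the gap $\epsilon$ to capacity shrinks. Concatenation \cite{For66} gives a first answer. The inner code has length of order $\epsilon^{-2}$ and is decoded by exhaustive search, so the cost is exponential in $1/\epsilon$.

For classical channels, much better answers came from message passing. Ar{\i}kan's polar codes \cite{Ari09} have length and complexity polynomial in $1/\epsilon$ \cite{GuX15,HAU14}. Kudekar, Richardson and Urbanke \cite{KRU13} proved that a single spatially coupled ensemble approaches capacity under belief propagation on all binary-input memoryless output-symmetric (BMS) channels at once. Their introduction singles out the properties one would like to combine: low complexity, fast convergence to capacity, and universality.

The physical output of a channel is in general a quantum state. The highest rate for a given set of signal states was found by Holevo and by Schumacher and Westmoreland \cite{Hol98,ScW97}. It can be strictly larger than what one obtains by measuring each output separately. To reach it, the receiver has to measure many outputs jointly, and it is not clear how to organize such a measurement by passing messages. This paper addresses that problem.

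\subsection{Prior Work on Polar and Coupled Codes}
Wilde and Guha \cite{WiG13} showed that polarization takes place for channels with quantum outputs. Their decoder is a sequence of optimal binary measurements on the whole block, and they left its efficient implementation open. Hirche and Reeb \cite{HiR18} proved that a blocklength subexponential in $1/\epsilon$ suffices. Hassani and Urbanke \cite{HaU14} made classical polar codes universal by coupling a chain of blocks with Reed--Solomon constraints. We use their construction.

\subsection{Prior Results for Pure-State Channels}
If the output states are pure, the information carried by an edge of a tree can be compressed into one qubit and some classical data. This is the basis of Renes' belief propagation with quantum messages \cite{Ren17}, analyzed further in \cite{PiR22}. Recent work extends it to larger alphabets and to LDPC ensembles \cite{MaP26,MPRP26}.

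\subsection{Prior Results for General Channels}
No such compression is known for mixed states. Brandsen, Mandal and Pfister \cite{BMP22} force the messages to be qubits by measuring at each node, which in general loses information. Wilde, Landon-Cardinal and Hayden \cite{WLH13} simplify the polar decoder, but do not obtain an efficient one at capacity. The general algorithm for pretty good measurements \cite{GLMQW22} has a cost governed by the inverse of the smallest eigenvalue of the state, which is exponential in the blocklength. As far as we know, no decoder for general mixed-state channels had size subexponential in a power of $1/\epsilon$.

\subsection{Main Results and Consequences}
Throughout, $\log$ has base two and
\[
Q(s)=s^{\log s/\log\log s}.
\]
We show that the polar code of length $n$ can be decoded, on any binary-input channel with quantum outputs, by a circuit of size $Q(n)^{O(1)}$ acting on polynomially many qubits. The gap to capacity is polynomially small in $n$, uniformly in the channel. Coupling then gives a single code for all symmetric channels. The decoder also makes two other basic coding theorems effective at the same cost: classical communication at the Holevo information of any channel, and entanglement distillation at the hashing rate of any state.

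To put the bound in perspective, a budget of $S$ gates buys a gap of $\exp(-\Omega(\sqrt{\log S\log\log S}))$. Exhaustive search buys a negative power of $\log S$.

The method does not compress the received state. Each node of the decoding tree is given two \emph{circuits}, one for the logarithm of its state and one for its posterior. The states have exponentially small eigenvalues. After a negligible perturbation, however, conditioning on a few bits changes a state by at most a polynomial factor in the operator order. We use the old logarithm to precondition the computation of the new one, separately at each scale of the spectrum, and only this polynomial factor enters the cost.

The idea of updating a Gibbs state with the help of its own Hamiltonian goes back to Hastings \cite{Has07}. The circuit primitives are those of \cite{GSLW19}, and the integral formulas we use are classical.

\subsection{Outline}
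Section~\ref{sec:unc} reviews a single polar block and the circuit primitives. Section~\ref{sec:cou} defines the coupled code. Section~\ref{sec:main} states the main theorem and derives it from a recursion theorem. The remaining proofs are in the appendices.

\section{Uncoupled Systems}\label{sec:unc}

\subsection{Sources and Channels}
\begin{definition}[Source]
A \emph{source} of dimension $d$ is a pair $\W=(\rho_0,\rho_1)$ of positive semidefinite $d\times d$ matrices with $\tr(\rho_0+\rho_1)=1$. It describes a bit and a quantum system $B$ in the joint state $\sum_x\ket x\bra x\otimes\rho_x$. We write
\[
\omega=\rho_0+\rho_1,\qquad \delta=\rho_0-\rho_1 .
\]
The distance between two sources is $\sum_x\|\rho_x-\rho_x'\|_1$.
\end{definition}

With $S(A)=-\tr A\log A$, the \emph{entropy}, the \emph{Bhattacharyya parameter} and the \emph{bias} of $\W$ are
\begin{gather*}
H(\W)=S(\rho_0)+S(\rho_1)-S(\omega),\\
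Z(\W)=2\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1,\qquad t(\W)=\|\delta\|_1 .
\end{gather*}
All three lie in $[0,1]$. The first is the conditional entropy of the bit given $B$.

\begin{definition}[Symmetric Channel]
A binary-input channel maps $x$ to a density matrix $\tau_x$. It is \emph{symmetric} if $\tau_1=J\tau_0J$ for a unitary $J$ with $J^2=\Id$. Its capacity is then $1-H(\tau_0/2,\tau_1/2)$ \cite{Hol98,ScW97}.
\end{definition}

BMS channels with finite output alphabet are the case of diagonal $\tau_x$. By padding, we always take $d$ to be a power of two.

\subsection{Polar Transform and Speed of Polarization}
Let $n=2^m$ and let $G_n$ be Ar{\i}kan's matrix \cite{Ari09}. Take $n$ independent copies of $\W$, with bits $x=(x_1,\dots,x_n)$, and set $u=xG_n$. The source $\W_n^{(i)}$ has the bit $u_i$, and its side information consists of $u_1,\dots,u_{i-1}$ and all $n$ quantum systems. By the chain rule,
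\[
\textstyle\sum_iH(\W_n^{(i)})=nH(\W).
\]
We will use the recursive structure of $G_n$ in the form
\begin{equation}\label{eq:compose}
\bigl(\W_M^{(i)}\bigr)_{M'}^{(i')}=\W_{MM'}^{((i-1)M'+i')}.
\end{equation}
This holds up to a permutation of the copies and an invertible linear relabeling of the known bits. We abbreviate $\W^-=\W_2^{(1)}$ and $\W^+=\W_2^{(2)}$.

The next two lemmas are proved in Appendix~\ref{app:pol}.

\begin{lemma}[Functionals]\label{lem:fun}
Let $H,Z,t$ be the functionals of $\W$. Then
\begin{gather*}
1-Z\le t\le\sqrt{1-Z^2},\qquad H\ge1-2t,\\
Z(\W^+)=Z^2,\qquad Z(\W^-)\le2Z-Z^2,\\
t(\W^-)=t^2,\qquad t(\W^+)\le2t .
\end{gather*}
\end{lemma}

\begin{lemma}[Speed of Polarization]\label{lem:speed}
There are absolute constants $c>0$ and $n_0$ such that for every source $\W$ and every $n=2^m\ge n_0$ the set
\[
\cB=\{i: Z(\W_n^{(i)})>n^{-7}\}
\]
satisfies $|\cB|\le n(H(\W)+n^{-c})$.
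\end{lemma}

We call the indices in $\cB$ \emph{bad} and all others \emph{good}.

\subsection{Energy and Posterior}
\begin{definition}[Energy and Posterior]
If $\omega$ is invertible, the \emph{energy} and the \emph{posterior} of $\W$ are the Hermitian operators
\[
K=-\ln\omega,\qquad X=\omega^{-1/2}\delta\,\omega^{-1/2}.
\]
\end{definition}

Since $-\omega\le\delta\le\omega$, we have $\|X\|\le1$. Moreover,
\begin{equation}\label{eq:rho}
\rho_x=\omega^{1/2}\,\frac{\Id+(-1)^xX}{2}\,\omega^{1/2}.
\end{equation}

\emph{Discussion:} For a classical channel, $X$ is the usual belief propagation message in the $D$-domain, and its recursion does not involve $K$. For a quantum channel $K$ and $X$ need not commute, and both have to be tracked.

The following bound is due to Barnum and Knill \cite{BaK02}.

\begin{lemma}[Pretty Good Measurement]\label{lem:pgm}
The measurement with operators $(\Id+(-1)^xX)/2$ guesses the bit of $\W$ with error probability at most $1-t(\W)$.
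\end{lemma}
\begin{proof}
Consider the inner product $\langle A,A'\rangle=\tr(\omega^{1/2}A\,\omega^{1/2}A')$ on Hermitian matrices. The error probability is $(1-\langle X,X\rangle)/2$. For $Y=\operatorname{sign}\delta$ we have $t=\langle Y,X\rangle$ and $\langle Y,Y\rangle\le1$. Hence $\langle X,X\rangle\ge t^2$, and $(1-t^2)/2\le1-t$.
\end{proof}

\subsection{Circuits and Encodings}\label{sec:enc}
The \emph{size} of a circuit is its number of two-qubit gates, which may be arbitrary unitaries.

\begin{definition}[Encoding]
A unitary $U$ on a system together with some ancilla qubits \emph{encodes} the matrix $A$ if $(\bra0\otimes\Id)U(\ket0\otimes\Id)=A$. A circuit \emph{$\eta$-encodes} $A$ if it is within $\eta$, in operator norm, of a unitary that encodes $A$.
\end{definition}

A \emph{use} of $U$ is an application of $U$ or $U^\dagger$, possibly controlled. We need the following constructions from \cite[Lemmas 52, 53 and Theorems 56, 41, 30]{GSLW19}. In each case the inputs are unitaries that encode the matrices $A$ or $A_j$.

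\begin{enumerate}
\item[(E1)] \emph{Products and sums.} The product $A_1\cdots A_r$ is encoded with one use of each input, on separate ancillas. If $\alpha\ge\sum_j|c_j|$, then $\sum_jc_jA_j/\alpha$ is encoded with one use of each input, on shared ancillas plus $O(\log r)$ new ones.
\item[(E2)] \emph{Polynomials.} If $A$ is Hermitian and $P$ is a real polynomial with $|P|\le1/2$ on $[-1,1]$, then $P(A)$ is encoded with $O(\deg P)$ uses.
\item[(E3)] \emph{Inversion.} If $A\ge\Id/\alpha$ with $\alpha\ge2$, then a matrix within $\eta$ of $A^{-1}/(2\alpha)$ is encoded with $O(\alpha\log(\alpha/\eta))$ uses.
\item[(E4)] \emph{Amplification.} If $\alpha>1$, $0<\nu<1/2$ and $\alpha\|A\|\le1-\nu$, then a matrix within $\eta$ of $\alpha A$ is encoded with $O(\alpha\nu^{-1}\log(\alpha/\eta))$ uses.
\end{enumerate}
The last three constructions add $O(1)$ ancillas. In all four, the number of further gates is polynomial in the number of uses and of ancillas.

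\begin{lemma}[Rounding]\label{lem:round}
Let $\|A\|\le1/2$ and let $\eta$ be smaller than a suitable absolute constant. If $U$ encodes $\tilde A$ and $\|\tilde A-A\|\le\eta$, then $U$ $O(\eta)$-encodes $A$.
\end{lemma}
\begin{proof}
Write the isometry $V=U(\ket0\otimes\Id)$ as
\[
V=\ket0\otimes\tilde A+V_\perp(\Id-\tilde A^\dagger\tilde A)^{1/2},
\]
where $V_\perp$ is an isometry whose range is orthogonal to the ancilla state $\ket0$. Replacing $\tilde A$ by $A$ gives an isometry $V'$. The square root is operator Lipschitz away from zero, so $\|V-V'\|=O(\eta)$. The operator
\[
V'V^\dagger+(\Id-V'V'^\dagger)(\Id-VV^\dagger)
\]
is within $O(\eta)$ of the identity. Its polar part $Y$ is a unitary with $\|Y-\Id\|=O(\eta)$ and $YV=V'$. Thus $YU$ encodes $A$.
\end{proof}

\section{Coupled Systems}\label{sec:cou}

\subsection{Spatially Coupled Code}
The following code is a version of the staircase of \cite{HaU14}. Let $n=2^m$ and let $\alpha_1,\dots,\alpha_n$ be the elements of the field $\mathbb F_n$.

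\begin{definition}[$(n,r,L)$ Code]
At each position $\ell\in[1,L]$ place $m$ binary words of length $n$. Multiply each word by $G_n$. The $i$-th bits of the $m$ resulting vectors at position $\ell$, read in a fixed basis, form a symbol $U_{\ell,i}\in\mathbb F_n$. For $\ell\notin[1,L]$ set $U_{\ell,i}=0$. The \emph{syndromes} are
\[
\sum_{i=1}^n\alpha_i^{\,j}\,U_{z-i,i},\qquad 0\le j<r,\quad 2\le z\le L+n,
\]
with $0^0=1$. The code consists of all choices of the $mL$ words for which every syndrome vanishes.
\end{definition}

This is a binary linear code of length $mnL$. Counting constraints shows that its rate is at least
\begin{equation}\label{eq:rate}
1-\frac rn\Bigl(1+\frac nL\Bigr).
\end{equation}

\subsection{Decoding Schedule}
\begin{lemma}[Schedule]\label{lem:sched}
Let $\cB\subseteq[1,n]$ with $|\cB|\le r$, and consider any $mL$ words whose syndromes are known. Suppose that for each word and each $i\notin\cB$ a subroutine returns $u_i$ when it is given $u_1,\dots,u_{i-1}$. Then all words can be recovered with polynomially many further operations. For each word, the subroutines are called once each, in increasing order of $i$.
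\end{lemma}
\begin{proof}
Process the diagonals $\{U_{z-i,i}\}_i$ in increasing order of $z$. The symbols $U_{z-i,i'}$ with $i'<i$ lie on earlier diagonals and are already known. Hence the subroutines supply all symbols of diagonal $z$ with $i\notin\cB$. At most $r$ unknown symbols remain, and the $r$ syndromes of this diagonal form a Vandermonde system for them.
\end{proof}

\emph{Discussion:} Each diagonal contains at most one symbol of each index. So only the size of $\cB$ matters, not its location. This is what makes the code universal.

\section{Main Results}\label{sec:main}

\subsection{Admissible Parameters}
\begin{definition}[Admissible Length]
A power of two $n$ is \emph{admissible} for $(d,\epsilon)$ if
\[
n\ge\max\{d,n_0\}\quad\text{and}\quad n^{-c}+2/n\le\epsilon .
\]
Here $c$ and $n_0$ are the constants of Lemma~\ref{lem:speed}. We enlarge $n_0$, once and for all, so that the estimates below which need $n$ to be large are valid.
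\end{definition}

The smallest admissible length is at most $(d/\epsilon)^{O(1)}$. All implied constants in this paper are absolute.

\subsection{Main Result}
\begin{theorem}[Universal Code with Quasi-Polynomial Decoder]\label{thm:main}
Let $d\ge2$, $0<\epsilon<1/2$ and $0<R\le1-\epsilon$. Let $n$ be the smallest admissible length and let $r=\lfloor n(1-R)\rfloor-1$. Then the $(n,r,n^2)$ code has rate at least $R$ and length $(d/\epsilon)^{O(1)}$.

For every symmetric channel of output dimension at most $d$ and capacity at least $R+\epsilon$ there is a quantum circuit of size
\[
Q(d/\epsilon)^{O(1)},
\]
acting on $(d/\epsilon)^{O(1)}$ qubits, which recovers any transmitted codeword with error probability at most $n^{-2}$.
\end{theorem}

\emph{Discussion:} The code is linear, so its encoder has polynomial size. As in \cite{KRU13}, the receiver knows the channel. The decoder depends on it only through the set $\cB$ and three $d\times d$ matrices, namely $J$ and the energy and posterior of one slightly perturbed channel use. The theorem bounds the size of the decoder; we do not study the cost of finding $\cB$.

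\subsection{Extensions}
Symmetry and binary inputs are not essential if the code may depend on the channel. Both corollaries are proved in Appendix~\ref{app:ext}.

\begin{corollary}[Arbitrary Channels]\label{cor:holevo}
Consider a memoryless channel of output dimension $d\ge2$ and a finite input ensemble with probabilities $p_a$ and outputs $\tau_a$. Let
\[
\textstyle\chi=S(\sum_ap_a\tau_a)-\sum_ap_aS(\tau_a).
\]
For $0<\epsilon<1/2$ there is a code of length $(d/\epsilon)^{O(1)}$ and rate at least $\chi-\epsilon$ whose average error probability is at most $\epsilon$. The sequence of inputs is computed by a circuit of polynomial size, and the decoder has size $Q(d/\epsilon)^{O(1)}$.
\end{corollary}

The rate in the next statement is the hashing bound of Devetak and Winter \cite{DeW05}.

\begin{corollary}[Entanglement Distillation]\label{cor:hash}
Let Alice and Bob share copies of a state on $AB$, where $A$ consists of qubits and $\dim AB\le d$. For $0<\epsilon<1/2$ there is a protocol on $n\le(d/\epsilon)^{O(1)}$ copies with the following properties. It uses classical messages from Alice to Bob only, and it borrows at most $n\log d$ EPR pairs. Up to an error $\epsilon$ in trace distance, it ends with at least
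\[
n\,\bigl(S(B)-S(AB)-\epsilon\bigr)
\]
more EPR pairs than it borrowed. Alice's circuit has polynomial size and Bob's has size $Q(d/\epsilon)^{O(1)}$.
\end{corollary}

Combined with teleportation, this transmits quantum states over any channel at its coherent information, given forward classical communication and a loan of entanglement.

\subsection{Proof of Main Result -- Theorem~\ref{thm:main}}
The proof has two ingredients. The first advances the pair $(K,X)$ through one stage of the polar transform. The second chains the stages to obtain a circuit for a single bit. We begin by defining a stage.

\begin{definition}[Regularized Stage]\label{def:stage}
Let $\W$ be a source with invertible $\omega$. Let $M\ge2$ be a power of two, $1\le i\le M$ and $0<\theta<1/2$. The side information of $\W_M^{(i)}$ consists of $i-1$ qubits holding the known bits and of $M$ copies of $B$. On this space let
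\[
\Omega=\Id\otimes\omega^{\otimes M},\qquad \tr\Omega=2^{i-1}.
\]
If $\W_M^{(i)}=(\rho_0^{(i)},\rho_1^{(i)})$, the \emph{regularized stage} outputs the source $\W'$ given by
\[
\rho_b'=(1-\theta)\rho_b^{(i)}+\theta\,2^{-i}\,\Omega .
\]
\end{definition}

\begin{theorem}[Recursion]\label{thm:rec}
In Definition~\ref{def:stage}, let $(K,X)$ and $(K',X')$ be the energy and posterior of $\W$ and $\W'$. Then
\[
\|K'\|\le M\|K\|+\ln(2^M/\theta).
\]
Let $\Lambda$ be at least this upper bound and let $0<\eta<1/4$. Given unitaries with $a$ ancillas which encode $K/(2\Lambda)$ and $X/2$, one can build circuits which $\eta$-encode $K'/(2\Lambda)$ and $X'/2$. They make at most
\[
q=\bigl(2^M\Lambda\,\theta^{-1}\log(1/\eta)\bigr)^{O(1)}
\]
uses of the given unitaries, contain $(qa)^{O(1)}$ other gates, and have $O(Ma+\log q)$ ancillas.
\end{theorem}

The proof is in Appendix~\ref{app:rec}. Note that $q$ depends on the logarithm of the smallest eigenvalue of $\omega$, and not on the dimension.

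\begin{theorem}[Bit Decoder]\label{thm:bit}
Let $\W$ be a source of dimension $d\le n$, where $n=2^m\ge n_0$. For every good index $i$ there is a circuit $V_i$ of size $Q(n)^{O(1)}$ on $n^{O(1)}$ qubits which guesses the bit of $\W_n^{(i)}$ from its side information with error probability at most $2n^{-7}$.
\end{theorem}
\begin{proof}
Set $\theta=n^{-9}$, $\Lambda=20n\ln n$ and $\eta=2^{-m^3}$. Write $n$ as a product of $O(m/\log m)$ powers of two, each between $2$ and $m$. For every factor $M$ we have $2^M\le n$. By \eqref{eq:compose}, $\W_n^{(i)}$ arises from $\W$ by one stage for each factor.

Replace $\rho_x$ by $(1-\theta)\rho_x+\theta\Id/(2d)$, and replace every stage by its regularized version. Call the final source $\tilde\W$, and call its posterior $\tilde X$.

\emph{The perturbation is small.} Let $\Delta$ be the distance between the true and the perturbed source at some stage. Initially $\Delta\le2\theta$. A stage applies a quantum channel to $M$ copies and then moves the result by at most $2\theta$. Hence $\Delta'\le M\Delta+2\theta$, and so $\Delta'+2\theta\le M(\Delta+2\theta)$. At the end,
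\begin{equation}\label{eq:dist}
\Delta\le4n\theta=4n^{-8}.
\end{equation}

\emph{The energies are polynomially bounded.} Initially $\|K\|\le\ln(d/\theta)\le10\ln n$. Also $\ln(2^M/\theta)\le10\ln n$ for every stage. Therefore each stage multiplies $\|K\|+10\ln n$ by at most $M$, and $\Lambda$ satisfies the hypothesis of Theorem~\ref{thm:rec} throughout.

\emph{The circuits.} The initial matrices $K/(2\Lambda)$ and $X/2$ are contractions of dimension $d$. They are encoded exactly by circuits with one ancilla and $d^{O(1)}$ gates. Apply Theorem~\ref{thm:rec} once for each stage, with $q=n^{O(1)}$.

If the circuits entering a stage have error $\eta_{\rm in}$, then replacing each use by an exact unitary shows that the new circuits have error at most $q\eta_{\rm in}+\eta$. The final error is therefore at most $n^{O(m/\log m)}\eta$, which is less than $n^{-20}$.

Each stage multiplies the number of ancillas by $O(M)$, up to an additive $O(\log n)$. So this number stays below $n^{O(1)}$. Controlling a circuit multiplies its size by a constant, so each stage multiplies the size by $n^{O(1)}$. We end with a circuit of size $n^{O(m/\log m)}=Q(n)^{O(1)}$ which $n^{-20}$-encodes $\tilde X/2$.

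\emph{The measurement.} Apply (E4) with $\nu=n^{-8}$, $\alpha=2(1-\nu)$ and accuracy $n^{-8}$. This makes $O(n^8\log n)$ uses, and it gives a unitary $U$ which encodes a matrix $A$ with $\|A-\tilde X\|=O(n^{-8})$. Prepare a qubit in the state $(\ket0+\ket1)/\sqrt2$, apply $U$ controlled by it, and measure it in the Hadamard basis. This realizes the measurement with operators $(\Id\pm(A+A^\dagger)/2)/2$.

By Lemma~\ref{lem:pgm}, its error probability on $\tilde\W$ is at most $1-t(\tilde\W)+O(n^{-8})$. By \eqref{eq:dist} and Lemma~\ref{lem:fun}, its error probability on $\W_n^{(i)}$ is then at most
\[
1-t(\W_n^{(i)})+O(n^{-8})\le Z(\W_n^{(i)})+O(n^{-8})\le2n^{-7}.\qedhere
\]
\end{proof}

The circuits $V_i$ all act on the same quantum systems. It remains to check that they do not disturb one another. Let
\[
\textstyle\ket\Psi=\sum_x\ket x_A\ket{\varphi_x}_{BE}
\]
be any pure state in which the bits in $A$ and the system $B$ form $n$ copies of $\W$. The vectors $\varphi_x$ are not normalized. The \emph{successive decoder} fills a register $D$ one bit at a time. For bad $i$, it is handed $u_i$ and copies it to $D_i$. For good $i$, it copies $D_1,\dots,D_{i-1}$ to its work space, applies $V_i$, adds the guess to $D_i$, and then undoes $V_i$ and the copying.

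\begin{lemma}[Successive Decoding]\label{lem:succ}
The output of the successive decoder is within $2n^{-5/2}$, in Euclidean norm, of $\sum_x\ket x_A\ket{\varphi_x}_{BE}\ket{xG_n}_D$ with a clean work space. The same is true if each $V_i$ is handed the true bits $u_1,\dots,u_{i-1}$ in place of $D_1,\dots,D_{i-1}$.
\end{lemma}
\begin{proof}
Consider step $i$ applied to the ideal state, in which $D_1,\dots,D_{i-1}$ are correct and nothing else has changed. The two versions of the decoder agree on this state. After $V_i$, the component with a wrong guess has squared norm $p\le2n^{-7}$. Adding the guess to $D_i$ differs from writing $u_i$ only on this component, and the difference has norm $\sqrt{2p}$. If $u_i$ is written, undoing the computation produces the next ideal state. All steps are unitary, so the errors add up to at most $n\sqrt{4n^{-7}}$.
\end{proof}

\emph{Proof of Theorem~\ref{thm:main}:} By \eqref{eq:rate}, the rate is at least $1-(r+1)/n\ge R$. The length is $mn^3$.

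Fix a channel and let $\W=(\tau_0/2,\tau_1/2)$. Since $H(\W)\le1-R-\epsilon$, Lemma~\ref{lem:speed} and admissibility give
\[
|\cB|\le n(1-R)-2\le r.
\]

Let $x$ be the transmitted codeword. The receiver draws a uniformly random binary vector $v$ of the same length and applies $J$ to every output at which $v$ equals one. It now holds the channel outputs for the input $x+v$. This input is uniformly distributed, whatever $x$ is, and its syndromes are those of $v$, which the receiver knows. So the $mn^2$ words of $x+v$ and their outputs are independent blocks, each consisting of $n$ copies of $\W$.

Run the schedule of Lemma~\ref{lem:sched}. As subroutines use the steps of the successive decoder, each followed by a measurement of $D_i$. Compare this with the process in which every step is handed the true earlier bits. The two processes agree up to the first wrong decision. In the second process the measurements can be deferred to the end, and by Lemma~\ref{lem:succ} a given word contains a wrong decision with probability at most $4n^{-5}$.

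Hence $x+v$, and with it $x$, is recovered except with probability $4mn^{-3}\le n^{-2}$. The decoder consists of at most $2mn^3$ circuits from Theorem~\ref{thm:bit} and polynomially many other gates. Since $n\le(d/\epsilon)^{O(1)}$, the bounds on size and width follow. \qed

\subsection{Conclusion and Outlook}
We have shown that the joint measurements needed to reach the Holevo capacity can be carried out, for every channel, at a cost which is quasi-polynomial in the inverse gap. Several questions remain.

\emph{Polynomial Size:} Each of the $O(\log n/\log\log n)$ stages costs a factor polynomial in $n$. This is because Theorem~\ref{thm:rec} is accurate in operator norm, whereas the decoder only needs accuracy on the states that actually occur. We do not know whether an average-case version of the recursion gives polynomial size.

\emph{Scaling:} The constant $c$ in Lemma~\ref{lem:speed} is very small, and coupling lengthens the code further. The best scaling exponent for channels with quantum outputs is open.

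\emph{Side Resources:} Corollary~\ref{cor:hash} borrows entanglement and uses classical messages. It would be desirable to transmit quantum states at the coherent information of every channel, at the same cost, without either.

\appendices

\section{Recursion -- Theorem~\ref{thm:rec}}\label{app:rec}
Set $\vartheta=\theta2^{-M}$. We first write $K'$ and $X'$ in terms of operators that are well conditioned, and then we build the circuits.

\emph{Step 1: Conditioning is a bounded perturbation.} Let $X_j$ and $K_j$ denote $X$ and $K$ acting on the $j$-th copy of $B$. By \eqref{eq:rho}, $\rho_b'=\Omega^{1/2}F_b\,\Omega^{1/2}$, where
\begin{equation}\label{eq:Fb}
F_b=\theta2^{-i}\Id+(1-\theta)\!\!\sum_{x:(xG_M)_i=b}\!\!\Pi_x\prod_{j=1}^M\frac{\Id+(-1)^{x_j}X_j}{2}.
\end{equation}
Here $\Pi_x$ projects the register of known bits onto the first $i-1$ entries of $xG_M$. The products over $j$ are positive semidefinite, and they sum to $\Id$ when $x$ runs over $\{0,1\}^M$. Hence $F=F_0+F_1$ satisfies
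\begin{equation}\label{eq:F}
\vartheta\Id\le F\le\Id,\qquad \omega'=\Omega^{1/2}F\,\Omega^{1/2}.
\end{equation}
It follows that $\vartheta\Omega\le\omega'\le\Omega\le\Id$. This proves the bound on $\|K'\|$, and it shows that the spectra of $\Omega$ and $\omega'$ lie in $[e^{-\Lambda},1]$. Furthermore,
\begin{equation}\label{eq:X}
X'=T^\dagger(F_0-F_1)\,T,\qquad T=\Omega^{1/2}\omega'^{-1/2}.
\end{equation}
From $T^\dagger FT=\Id$ we get $\|T\|\le\vartheta^{-1/2}$.

\emph{Step 2: One scale at a time.} Let $K_\Omega=-\ln\Omega=\sum_jK_j$. For real $k$ put $\lambda=e^{-k}$ and
\begin{align*}
A_k&=\Omega^{1/2}(\Omega+\lambda)^{-1/2}=(\Id+e^{K_\Omega-k})^{-1/2},\\
B_k&=\lambda^{1/2}(\Omega+\lambda)^{-1/2}=(\Id+e^{k-K_\Omega})^{-1/2},\\
N_k&=A_kFA_k+B_k^2=\Id-A_k(\Id-F)A_k .
\end{align*}
By \eqref{eq:F} we have $\vartheta\Id\le N_k\le\Id$ for every $k$, and
\[
\omega'+\lambda=(\Omega+\lambda)^{1/2}N_k(\Omega+\lambda)^{1/2}.
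\]
Inverting this identity gives
\begin{align}
\lambda(\omega'+\lambda)^{-1}&=B_kN_k^{-1}B_k,\label{eq:r1}\\
\lambda^{1/2}\Omega^{1/2}(\omega'+\lambda)^{-1}&=A_kN_k^{-1}B_k.\label{eq:r2}
\end{align}
Although $\lambda$ may be exponentially small, the right-hand sides contain only contractions and the inverse of a matrix with condition number at most $1/\vartheta$.

\emph{Step 3: Summing over the scales.} For $y\in[e^{-\Lambda},1]$, and with $\lambda=e^{-k}$,
\[
\int_{\mathbb R}\Bigl(\frac{\lambda}{y+\lambda}-\frac{\lambda}{1+\lambda}\Bigr)dk=-\ln y,\qquad
\int_{\mathbb R}\frac{\sqrt{\lambda y}}{y+\lambda}\,dk=\pi .
\]
Both integrands are analytic in $k$ on the strip $|\operatorname{Im}k|\le\pi/2$. There they are $O(e^{-\Delta/2})$, where $\Delta$ is the distance from $\operatorname{Re}k$ to $[0,\Lambda]$. Their integrals along horizontal lines in the strip are thus $O(\Lambda)$ in absolute value. By \cite[Theorem 5.1]{TrW14}, the trapezoidal rule with step $h\le1$ has error $O(\Lambda e^{-\pi^2/h})$. Restricting it to the grid
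\[
\cK=h\mathbb Z\cap[-D,\Lambda+D]
\]
adds an error $O(e^{-D/2})$. So for any $\eta'\in(0,1/4)$, both errors together are at most $\eta'$ for some $D$ and $1/h$ of order $\log(\Lambda/\eta')$.

Apply the first quadrature formula to $\omega'$ and to $\Omega$ and subtract. Apply the second to $\omega'$ and multiply by $T$ from the left. With \eqref{eq:r1} and \eqref{eq:r2} we obtain
\begin{gather}
\Bigl\|K'-K_\Omega-h\sum_{k\in\cK}\bigl(B_kN_k^{-1}B_k-B_k^2\bigr)\Bigr\|\le2\eta',\label{eq:Ksum}\\
\Bigl\|T-\frac h\pi\sum_{k\in\cK}A_kN_k^{-1}B_k\Bigr\|\le\vartheta^{-1/2}\eta'.\label{eq:Tsum}
\end{gather}

\emph{Step 4: The circuits.} Call a quantity \emph{moderate} if it is bounded by a fixed power of $2^M\Lambda\theta^{-1}\log(1/\eta')$. Say that a matrix $Y$ is \emph{available} if, with a moderate number of uses, we can encode $\tilde Y/\alpha$, where $\alpha$ and $\|\tilde Y-Y\|/\eta'$ are moderate. By (E1), available matrices are closed under products of boundedly many factors. They are also closed under linear combinations with moderately many terms and moderate coefficients.

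By (E1), we can encode $K_\Omega/(2\Lambda M)$ exactly. Each factor $(\Id\pm X_j)/2$ can be encoded exactly after division by $3/2$. Hence \eqref{eq:Fb} gives exact encodings of $F_0/\alpha$ and $F_1/\alpha$ with $\alpha=O(3^M)$.

Regard $A_k$ and $B_k$ as functions of $K_\Omega/(2\Lambda M)$. These functions are analytic and bounded by one on the strip of half-width $\pi/(4\Lambda M)$, because $|1+e^z|\ge1$ for $|\operatorname{Im}z|\le\pi/2$. By Bernstein's theorem \cite[Theorem 8.2]{Tre13}, they are approximated within $\eta'$ on $[-1,1]$ by real polynomials of degree $O(\Lambda M\log(\Lambda M/\eta'))$. Applying (E2) to one quarter of these polynomials shows that $A_k$ and $B_k$ are available, with Hermitian approximants.

Consequently $N_k=\Id-A_k(\Id-F)A_k$ is available, with a Hermitian approximant. For $\eta'$ small enough this approximant is at least $\vartheta\Id/2$. On such matrices inversion has Lipschitz constant $4/\vartheta^2$. By (E3), $N_k^{-1}$ is available.

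The size of $\cK$ is moderate. So \eqref{eq:Ksum} and \eqref{eq:Tsum} show that $K'$ and $T$ are available, and then $X'$ is available by \eqref{eq:X}. Finally, $\|K'\|\le\Lambda$ and $\|X'\|\le1$. We can therefore use (E4), with $\nu=1/4$, to restore the normalizations $2\Lambda$ and $2$.

The result encodes $K'/(2\Lambda)$ and $X'/2$ up to a moderate multiple of $\eta'$. Choose $\eta'=(\eta\theta/(2^M\Lambda))^{C}$ with a large constant $C$. Then all smallness requirements above hold, and every moderate quantity is at most $q$. By Lemma~\ref{lem:round}, the circuits are $\eta$-encodings.

The constructions (E1)--(E4) are nested to a bounded depth. The only product with unboundedly many factors is the one in \eqref{eq:Fb}, which has $M+1$. This gives the stated numbers of gates and ancillas. \qed

\section{Polarization -- Lemmas~\ref{lem:fun} and \ref{lem:speed}}\label{app:pol}

\emph{Proof of Lemma~\ref{lem:fun}:} The bounds $1-Z\le t\le\sqrt{1-Z^2}$ are the Fuchs--van de Graaf inequalities for unnormalized states; see \cite{ANSV08}.

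The matrix $\sigma=(\omega+|\delta|)/2$ satisfies $\sigma\ge\rho_0$ and $\sigma\ge\rho_1$. Operator monotonicity of the logarithm and Klein's inequality give
\[
H\ge\tr\omega(\log\omega-\log\sigma)\ge-\log\tr\sigma=1-\log(1+t),
\]
which is at least $1-2t$.

The two transformed sources are
\[
\rho_u^-=\sum_x\rho_{u+x}\otimes\rho_x,\qquad
\rho_x^+=\sum_u\ket u\bra u\otimes\rho_{u+x}\otimes\rho_x .
\]
Their differences are $\delta^-=\delta\otimes\delta$ and
\[
\textstyle\delta^+=\frac12\sum_u\ket u\bra u\otimes\bigl((-1)^u\delta\otimes\omega+\omega\otimes\delta\bigr).
\]
This proves both claims on $t$.

The claims on $Z$ are those of \cite{WiG13}, stated here for sources. The fidelity is multiplicative under tensor products and additive over orthogonal blocks, which gives $Z(\W^+)=Z^2$. There is a measurement of $B$ which turns $\W$ into a classical source with the same $Z$ \cite{FuC95}. Applying it to both copies cannot decrease $Z(\W^-)$, and for classical sources $Z(\W^-)\le2Z-Z^2$ by \cite{Ari10}. \qed

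\emph{Proof of Lemma~\ref{lem:speed}:} We use a contracting potential, as in \cite{GuX15,HAU14}, followed by a bootstrap, as in \cite{ArT09}. For $0<b\le1$ let $\Phi=Z^{1/2}t^b$. By Lemma~\ref{lem:fun},
\[
\frac{\Phi(\W^+)+\Phi(\W^-)}2\le\Phi(\W)\,\frac{2^b\sqrt Z+t^b\sqrt{2-Z}}2 .
\]
If $t\le1/4$, Cauchy--Schwarz bounds the last fraction by $\sqrt{(4^b+16^{-b})/2}$. If $t>1/4$, then $Z\le z_0=\sqrt{15}/4$, and the fraction is at most $2^b(\sqrt{z_0}+\sqrt{2-z_0})/2$. For small $b$ both bounds are less than one. Fix such a $b$, and let $\gamma<1$ be the larger bound.

Let $\W_j$ be obtained from $\W$ by $j$ independent, uniformly random steps $\pm$. Then $\W_m$ is $\W_n^{(i)}$ for a uniformly random $i$. Write $H_j,Z_j,t_j,\Phi_j$ for the functionals of $\W_j$. We have $\mathbb E\Phi_j\le\gamma^j$ and $\mathbb EH_j=H(\W)$.

Choose an integer $g$ with $\gamma^{1/4}\le2^{-2/g}$ and $2^g\ge28g$. Set $\ell=\lfloor m/(2g)\rfloor$ and $j=m-g\ell\ge m/2$. Except with probability $\gamma^{j/2}$ we have $\Phi_j\le\gamma^{j/2}$. If in addition $Z_j>\gamma^{j/2}$, then $t_j\le\gamma^{j/4}$, and so $H_j\ge1-2\gamma^{j/4}$. By Markov's inequality, for large $m$,
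\[
\mathbb P\{Z_j>\gamma^{j/2}\}\le H(\W)+5\gamma^{m/8}.
\]

On the complementary event, $Y=-\log Z_j$ is at least $4\ell$. A plus step doubles $Y$, and a minus step lowers it by at most one. Split the remaining steps into $g$ runs of length $\ell$. Except with probability $g2^{-\ell}$, every run contains a plus step. Such a run takes $Y$ to at least $2Y-3\ell$, that is, it at least doubles $Y-3\ell$. At the end,
\[
Y\ge2^g\ell\ge2^gm/(4g)\ge7m .
\]
Hence $|\cB|/n\le H(\W)+5\gamma^{m/8}+g2^{-\ell}$. For a small enough $c$ and large $m$, this is at most $H(\W)+n^{-c}$. \qed

\section{Extensions -- Corollaries~\ref{cor:holevo} and \ref{cor:hash}}\label{app:ext}

\emph{Proof of Corollary~\ref{cor:holevo}:} By Carath\'eodory's theorem, we may assume that the ensemble has at most $d^2+1$ members. Round the probabilities to multiples of $2^{-s}$, where $2^s=(d/\epsilon)^{O(1)}$. By continuity of the entropy (Fannes' inequality), $s$ can be chosen so that $\chi$ changes by at most $\epsilon/2$. The input is now a function of $s$ uniform bits $x^1,\dots,x^s$.

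Let $\W^j$ be the source with bit $x^j$ and side information $(x^1,\dots,x^{j-1},B)$. Its dimension is at most $2^sd$. By the chain rule, $\sum_j(1-H(\W^j))$ is the Holevo information of the rounded ensemble. Take $n=(d/\epsilon)^{O(1)}$ with $n\ge\max\{2^sd,n_0\}$, $sn^{-c}\le\epsilon/2$ and $2sn^{-5/2}\le\epsilon$.

Use one polar block for each $j$. Put message bits on its good indices, and put uniformly random bits, known to the receiver, on its bad indices. By Lemma~\ref{lem:speed}, the rate is at least $\chi-\epsilon$. Run the successive decoders for $j=1,\dots,s$ in turn. By Lemma~\ref{lem:succ}, the final state is within $2sn^{-5/2}$ of the ideal one, so the error probability is at most $\epsilon$. This is an average over the random bits, and we fix them to values which do at least as well as the average. \qed

\emph{Proof of Corollary~\ref{cor:hash}:} The reduction to two decoding problems is that of \cite{ReB08,RDR12}. We include it for completeness.

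Assume first that $A$ is one qubit, and purify the state as $\sum_z\ket z_A\ket{\varphi_z}_{BE}$. With a new qubit $C$, let
\[
\textstyle\ket{\xi_x}=\sum_z(-1)^{xz}\ket z_C\ket{\varphi_z}_{BE}.
\]
Let $\W_1$ be the source with $\rho_z=\tr_E\ket{\varphi_z}\bra{\varphi_z}$. Let $\W_2$ be the source with matrices $\frac12\tr_E\ket{\xi_x}\bra{\xi_x}$. Each $\tr_E\ket{\xi_x}\bra{\xi_x}$ has entropy $S(AB)$, and their average is $\rho_0\oplus\rho_1$. Therefore
\begin{equation}\label{eq:two}
H(\W_1)+H(\W_2)=1+S(AB)-S(B).
\end{equation}

On $n$ copies, Alice applies the CNOT circuit $z\mapsto zG_n$. In the Hadamard basis it acts by the inverse transpose of $G_n$, which is $G_n$ with the order of rows and columns reversed. So it is a polar transform in both bases. Let $\cB_1$ and $\cB_2$ be the sets of her qubits which carry the bad bits of $\W_1$ and of $\W_2$.

Suppose for the moment that Bob may use the qubits in $\cB_1$ as controls in the computational basis, and afterwards those in $\cB_2$ as controls in the Hadamard basis. He runs the successive decoder for $\W_1$ and inverts $G_n$, obtaining a copy of $z$ in $C^n$. In the coordinates which precede Alice's circuit, the ideal state is now
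\[
\sum_z\ket z_A\ket z_C\ket{\varphi_z}=2^{-n/2}\sum_x\ket{\hat x}_A\ket{\xi_x},
\]
where $\ket{\hat x}$ is the Hadamard basis. Next he runs the successive decoder for $\W_2$, which writes the transform of $x$ into a register $D$. Controlled by $D$, he removes the phases $(-1)^{x\cdot z}$ from $C$.

By Lemma~\ref{lem:succ}, the result is within $4n^{-5/2}$ of a product state. One factor is $\ket{\xi_0}^{\otimes n}$, which is the original state with $A$ moved to Bob. In the other, each of Alice's qubits is maximally entangled with one qubit of $D$.

The qubits in $\cB_1\setminus\cB_2$ serve as controls in one basis only, and so do those in $\cB_2\setminus\cB_1$. Alice can therefore measure them at the start and send the outcomes. She teleports the qubits in $\cB_1\cap\cB_2$, using borrowed pairs. The net gain is
\[
n-|\cB_1\cup\cB_2|-|\cB_1\cap\cB_2|=n-|\cB_1|-|\cB_2|
\]
pairs. By \eqref{eq:two} and Lemma~\ref{lem:speed}, this is at least $n(S(B)-S(AB)-2n^{-c})$.

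If $A$ consists of $a\le\log d$ qubits, apply the protocol to one qubit after the other. In each round, count the qubits already moved as part of $B$ and those not yet treated as part of $E$. All sources have dimension at most $d$, and the entropy differences telescope to $S(B)-S(AB)$. It suffices to take $n\ge\max\{d,n_0\}$ with $2an^{-c}\le\epsilon$ and $8an^{-5/2}\le\epsilon$. \qed

\end{document}
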